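\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\R{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sk}{\Sigma_{\rm kin}}
\newcommand{\Sp}{\Sigma_{\rm pot}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Classical limit for pure states]
{On the classical limit of the Hartree equation: pure states and unbounded forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the classical limit of the Hartree equation for arbitrary pure states of bounded
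energy, globally in time and hence through all caustics. The interaction is repulsive, with a
force of size $|x|^{\gamma-1}$ at the origin, $0<\gamma\le1$. We prove that the Wigner measures
solve the Vlasov equation if $\gamma>1/3$, in any dimension, and for all $\gamma>0$ in dimension
one. The whole range $\gamma>0$ is reached in any dimension if the potential is softened on a
vanishing length of at least $\eps^{2/3}$. This also yields global solutions of the Vlasov
equation for measure data. At $\gamma=0$, that is for a logarithmic potential, the conclusion is
shown to be false, with or without softening. The proof combines a normal form, an interaction
Morawetz estimate and compensated integrability.
\end{abstract}

\maketitle

\section{Introduction}

Self-consistent field models replace a many-body wave function by one-body functions which move
in the field that they generate. The basic example is the Hartree equation
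\begin{equation}\label{hartree}
i\eps\partial_t\psi^\eps=-\frac{\eps^2}{2}\Delta\psi^\eps+(V*|\psi^\eps|^2)\psi^\eps,
\qquad \psi^\eps_{\mid t=0}=\psi^\eps_{\rm in},\qquad x\in\R^d.
\end{equation}
As $\eps\to0_+$, the Wigner measure $\mu$ of $\psi^\eps$ is expected to solve the Vlasov equation
\begin{equation}\label{vlasov}
\partial_t\mu+\diver_x(\xi\mu)-\diver_\xi\big((\nabla V*\rho_\mu)\,\mu\big)=0,
\qquad \rho_\mu=\int\mu(\cdot,d\xi).
\end{equation}
Jin, Sparber and Zhou \cite{JSZ} established such a limit for a two-component system with a
smooth coupling. For an even, translation invariant coupling and identical components, their
system reduces to \eqref{hartree} up to a gauge. They point out that Wigner methods for nonlinear
models tend to need extra hypotheses on the quantum state, which their setting avoids. Our aim is
to find out how singular the interaction can be before such hypotheses become necessary.

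The difficulty is that $\mu$ is only a measure, so that a singular force cannot be multiplied by
it. Lions and Paul \cite{LiPa} treat arbitrary states when the force is bounded and continuous.
For singular forces, including the Coulomb force, the limit is known for mixed states obeying
Schatten norm bounds which exclude pure states \cite{LiPa,MaMa,La,LS}, and for monokinetic states
before caustics appear \cite{Zh,AC,GP}. For general pure states and all times, the closest earlier
result is that of Zhang, Zheng and Mauser \cite{ZZM} on the one-dimensional
Schr\"odinger--Poisson system, where the force is bounded and has a jump; see \cite{ZM} for the
corresponding measure solutions. We know of no result of this kind for an unbounded force.
Derivations of \eqref{vlasov} from classical particles do reach unbounded forces
\cite{HJ,DJ,HL}, but they concern regular limits and well-distributed or random data.

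We consider repulsive radial potentials with $|\nabla V(x)|\approx|x|^{\gamma-1}$ near the
origin, such as $V(x)=\exp(-|x|^\gamma)$. The initial data only need to be tight and of bounded
energy. Theorem \ref{thm:main} shows that the Wigner measures solve \eqref{vlasov} for all times
in each of the following cases:
\begin{itemize}
\item[(I)] $d=1$ and $0<\gamma\le1$;
\item[(II)] $d\ge2$ and $1/3<\gamma\le1$;
\item[(III)] $d\ge1$ and $0<\gamma\le1$, with $|x|$ replaced in $V$ by $\sqrt{|x|^2+a^2}$, where
$\eps^{2/3}\le a=a(\eps)\to0$.
\end{itemize}
The force term is a principal value, whose existence is part of the result. The underlying
estimate says that interactions at distances below $r$ change an observable by $O(r^\theta)$,
$\theta>0$, uniformly as $\eps\to0_+$. Theorem \ref{thm:log} shows that the conclusion fails at
$\gamma=0$, which for $d=2$ is the Coulomb singularity. The condition $\gamma>0$ in (I) and (III)
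is therefore sharp. We leave open the unsoftened equation with $d\ge2$ and $\gamma\le1/3$. As in
\cite{LiPa,ZZM}, convergence holds along subsequences, and uniqueness of the limit is not claimed.

We never estimate the force in absolute value. After a symmetrization of the kind used for
vortex sheets \cite{Sch}, its effect is linear in the relative velocity of two nearby particles,
up to controlled errors. The radial part of this velocity is removed by a normal form. What
remains couples the direction of the force to the velocity \emph{transverse} to it, and this
quantity is controlled by a determinant of the stress tensor. Two known tools enter. One is the
interaction Morawetz identity \cite{CKSTT} in the form given by Planchon and Vega \cite{PV}, with
the sign of the Hartree term as in \cite{GV}; a Morawetz multiplier is also used for mean-field
limits in \cite{NN}. The other is Serre's compensated integrability \cite{Se1}. Serre applied it
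to Vlasov equations, with the interaction stress used below, in \cite{Se2}, and to hard sphere
collisions in \cite{Se3}. Our contribution is the reduction of the short-range force to these
two estimates.

Section \ref{sec:setup} fixes the assumptions and Section \ref{sec:wigner} recalls what we need
about Wigner measures. The space-time estimates are derived in Section \ref{sec:apriori} and
applied to the short-range force in Section \ref{sec:short}. We pass to the limit in Section
\ref{sec:limit}, and Section \ref{sec:log} contains the counterexample.

\section{The Hartree equation}\label{sec:setup}

\subsection{Basic set-up}
Let $0<\gamma\le1$ and let $W\in C^1((0,\infty))$ satisfy $W\ge0$ and
\begin{equation}\label{hyp}
\Lambda^{-1}s^{\gamma-1}\le-W'(s)\le\Lambda s^{\gamma-1}\quad(s\le2),\qquad
0\le-W'(s)\le\Lambda\quad(s\ge2).
\end{equation}
In particular $W$ is bounded. We take
\[
V(x)=W\big(\sqrt{|x|^2+a^2}\big),\qquad K(x):=-\nabla V(x)=k(|x|)\,\hat x,\qquad \hat x=x/|x|,
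\]
where $a=0$ in cases (I) and (II), and $\eps^{2/3}\le a\le1/2$ in case (III). The force for $a=0$
is denoted by $K^0$. Put
\[
g(s):=s^2(s+a)^{\gamma-2}.
\]
Then $k(s)\approx g(s)/s$ for $s\le1$, and $0\le k(s)\lesssim1$ for $s\ge1$. The function
$g(s)/s^\gamma$ is nondecreasing and $g(s)/s^2$ is nonincreasing. Moreover $g(s)\le s^\gamma$,
and $g(s)\approx s^\gamma$ for $s\ge a$. On the data we assume
\begin{equation}\label{data}
\|\psi^\eps_{\rm in}\|_{L^2}=1,\qquad \|\eps\nabla\psi^\eps_{\rm in}\|_{L^2}\le E,\qquad
\{|\psi^\eps_{\rm in}|^2\}\ \text{is tight}.
\end{equation}

\subsection{Existence of solutions and conservation laws}
Equation \eqref{hartree} is globally well-posed in $H^1$ and conserves mass and energy
\cite{Caz}. Hence $\|\eps\nabla\psi^\eps(t)\|_{L^2}$ is bounded uniformly in $t$ and $\eps$.
Higher regularity propagates. By continuous dependence in $H^1$, it suffices to prove the
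estimates of Sections \ref{sec:apriori} and \ref{sec:short} for solutions in $H^\infty$.

We drop the superscript $\eps$ and write
\[
\rho=|\psi|^2,\qquad j=\eps\operatorname{Im}(\bar\psi\nabla\psi),\qquad
\Sk=\eps^2\operatorname{Re}(\nabla\psi\otimes\nabla\bar\psi).
\]
Then $j\otimes j\le\rho\,\Sk$, and
\begin{equation}\label{cons}
\partial_t\rho+\diver j=0,\qquad
\partial_tj+\diver\Sk=\frac{\eps^2}{4}\nabla\Delta\rho+\rho\,(K*\rho).
\end{equation}
Since $j$ is bounded in $L^1$, the densities stay tight on bounded time intervals.

\section{Review of Wigner measures}\label{sec:wigner}

The Wigner transform of $\psi$ is
\[
w^\eps[\psi](x,\xi)=\frac1{(2\pi)^d}\int\psi\Big(x-\frac\eps2z\Big)
\bar\psi\Big(x+\frac\eps2z\Big)e^{iz\cdot\xi}\,dz.
\]
For $\eta\in\R^d$ put $h=\eps\eta/2$. The moments of $w^\eps[\psi]$ against $e^{i\eta\cdot\xi}$
and $\xi e^{i\eta\cdot\xi}$ are
\begin{align*}
R(x)&=\psi(x+h)\bar\psi(x-h),\\
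J(x)&=\frac{\eps}{2i}\big(\nabla\psi(x+h)\bar\psi(x-h)-\psi(x+h)\nabla\bar\psi(x-h)\big).
\end{align*}
We use the following facts from \cite{LiPa,GMMP}. Any sequence satisfying \eqref{data} has a
subsequence along which $w^\eps$ converges in $\mathcal S'$ to a probability measure $\mu$ with
$\int|\xi|^2d\mu\le E^2$. Along it, the position and momentum densities converge narrowly (that
is, against bounded continuous functions) to the marginals of $\mu$. Also, for every $\eta$,
\begin{equation}\label{RJ}
R\to\int e^{i\eta\cdot\xi}\mu(\cdot,d\xi),\qquad
J\to\int\xi e^{i\eta\cdot\xi}\mu(\cdot,d\xi)\qquad\text{narrowly}.
\end{equation}
For a kernel $Y$ let $Y_h(z)=\frac12\int_{-1}^1Y(z+\tau h)\,d\tau$. If $\psi$ solves
\eqref{hartree}, then
\begin{equation}\label{Req}
\partial_tR+\diver J=i\,\eta\cdot(K_h*\rho)\,R.
\end{equation}

\section{Space-time estimates}\label{sec:apriori}

In this section and the next we fix $T>0$ and $0<|\eta|\le\eta_0$, and put
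\[
[z]:=|z|+|h|,\qquad \ell:=a+4|h|.
\]
We take $\eps$ so small that $\ell\le1$ and, in case (III), $4|h|\le a$. Implicit constants may
depend on $d,\gamma,W,E,T,\eta_0$, but not on $\eps$, $a$ or any length scale. Sums over scales
run over powers of $2$.

\subsection{The interaction Morawetz estimate}
The role of the relative velocity is played by
\[
D(x,y):=\eps(\nabla_x+\nabla_y)\big(\psi(x)\bar\psi(y)\big).
\]
Note that $D(y,x)=\overline{D(x,y)}$ and $\iint|D|^2\lesssim1$.

\begin{lemma}\label{lem:mor}
For all $s>0$,
\[
\int_0^T\!\!\iint_{|x-y|\le s}|D|^2
+\int_0^T\!\!\iiint_{|x-y|,|x-z|\le s}|x-z|\,k(|x-z|)\,\rho(x)\rho(y)\rho(z)\lesssim s.
\]
\end{lemma}

\begin{proof}
Let $A(z)=\sqrt{|z|^2+s^2}$ and $M(t)=\iint\nabla A(x-y)\cdot j(x)\rho(y)$, so that
$|M|\lesssim1$. By \eqref{cons}, integration by parts and the oddness of $K$,
\begin{align*}
M'={}&\iint\nabla^2A(x-y):\Big(\Sk(x)\rho(y)-j(x)\otimes j(y)
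+\frac{\eps^2}4\nabla\rho(x)\otimes\nabla\rho(y)\Big)\\
&+\frac12\iiint\big(\nabla A(x-y)-\nabla A(z-y)\big)\cdot K(x-z)\,\rho(x)\rho(y)\rho(z).
\end{align*}
Since $\eps\bar\psi\nabla\psi=\frac\eps2\nabla\rho+ij$, the first line equals
$\frac12\iint\bar D\cdot\nabla^2A(x-y)D$. Both integrands are now nonnegative, because $A$ is
convex and $k\ge0$. As $\nabla^2A\gtrsim s^{-1}$ on the ball of radius $2s$, integration in time
gives the claim.
\end{proof}

For $s\ge\ell$ we introduce the local masses
\[
m_s(x)=\int_{|x-z|\le s}\rho(z)\,dz,\qquad
n_s(x)=\frac1{g(s)}\int_{|x-z|\le s}g([x-z])\,\rho(z)\,dz,
\]
and we use $m_s$ also for $s<\ell$. We have $n_s\lesssim m_s\le1$, and the mass of the shell
$s/8\le|x-z|\le s$ is $\lesssim n_s(x)$.

\begin{lemma}\label{lem:mass}
For $s\ge\ell$ one has $\int_0^T\!\int\rho\,m_sn_s\lesssim s^{1-\gamma}$. If $a=0$, then
$\int_0^T\!\int\rho\,m_s^2\lesssim s^{1-\gamma}$ for all $s>0$.
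\end{lemma}

\begin{proof}
We may assume $s\le1$. Let $a=0$. For $s'\le s$, the triples with
$\max(|x-y|,|x-z|)\in(s'/2,s']$ have time-integrated mass $\lesssim(s')^{1-\gamma}$, by Lemma
\ref{lem:mor} and the symmetry in $y,z$. Summation gives the second claim for $\gamma<1$, and it
is trivial for $\gamma=1$.

For the first claim, use $g([z])\lesssim g(|z|)+g(|h|)$ and Lemma \ref{lem:mor} to get
\[
g(s)\int_0^T\!\!\int\rho\,m_sn_s\lesssim s+g(|h|)\int_0^T\!\!\int\rho\,m_s^2.
\]
If $a=0$, the last term is $\lesssim|h|^\gamma s^{1-\gamma}\le s$. In case (III) it is
$\lesssim\eps^2a^{\gamma-2}\le a^{1+\gamma}\le s$.
\end{proof}

\subsection{The transverse relative velocity}
We need Serre's inequality \cite{Se1,Se2}. If $\mathbf M$ is an integrable field of positive
semidefinite symmetric $3\times3$ matrices on $\R^3$ whose row-wise divergence is a finite
measure, then
\begin{equation}\label{serre}
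\int_{\R^3}(\det\mathbf M)^{1/2}\le C\,\|\operatorname{Div}\mathbf M\|_{\mathcal M}^{3/2}.
\end{equation}
Let $\Pi_z$ denote the orthogonal projection onto $z^\perp$.

\begin{lemma}\label{lem:serre}
Let $d\ge2$, $\eps^{2/3}\le s\le1$ and $|h'|\le s$. Then
\[
\int_0^T\!\!\iint_{|x-y|\le s}g(|x-y|)^{1/2}\,|\Pi_{x-y}D(x+h',y)|\,|\psi(x)||\psi(y)|\lesssim s.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Tile $\R^d$ by cubes $Q$ of side $s$, and let $Q^*$ be the closed concentric cube
of side $3s$. At a fixed time, put $m_Q=\int_{Q^*}\rho$ and discard the cubes with $m_Q=0$. Set
$U=m_Q^{-1}\int_{Q^*}j$ and $u=(-i\eps\nabla-U)\psi$, and define
\begin{align*}
P_Q&=\int_{Q^*}\operatorname{Re}(u\otimes\bar u)=\int_{Q^*}\Sk-m_Q\,U\otimes U,\\
S_Q&=\iint_{x\in Q,\,|x-y|\le s}g(|z|)\,\hat z\otimes\hat z\,\rho(x)\rho(y),\qquad z=x-y.
\end{align*}
Let $v_i$ be an orthonormal eigenbasis of $P_Q$, with eigenvalues $p_i\ge0$. Since
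$D(x,y)=i(u(x)\bar\psi(y)-\psi(x)\bar u(y))$, we have
$\iint_{Q^*\times Q^*}|v_i\cdot D|^2\le4m_Qp_i$. Now use
$|\Pi_zD|\le\sum_i|\Pi_zv_i||v_i\cdot D|$ and the Cauchy--Schwarz inequality. The part $x\in Q$ of
the spatial integral in the lemma is then
\[
\lesssim\Big(m_Q\sum_ip_i\,(\tr S_Q-v_i\cdot S_Qv_i)\Big)^{1/2}
\le\big(m_Q\,e_2(P_Q+S_Q)\big)^{1/2}.
\]
Here $e_2$ is the sum of the principal $2\times2$ minors, and we used
\[
e_2(P+S)=e_2(P)+e_2(S)+\tr P\tr S-\tr(PS).
\]
It remains to prove, for each such minor $\det'$, that
\begin{equation}\label{minor}
\int_0^T\sum_Q\big(m_Q\,{\det}'(P_Q+S_Q)\big)^{1/2}dt\lesssim s.
\end{equation}
We take the minor belonging to the variables $x'=(x_1,x_2)$.

\emph{Step 2.} Define the positive semidefinite matrix-valued measure
\[
\Sp=\frac12\iint_{|x-y|\le1}\int_0^1(x-y)\otimes K(x-y)\,\delta_{y+\tau(x-y)}\,
d\tau\,\rho(x)\rho(y)\,dx\,dy.
\]
Testing against a vector field shows that $-\diver\Sp=\rho\,((K\mathbf 1_{|z|\le1})*\rho)$.
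Moreover $S_Q\lesssim\Sp(Q^*)$. Let $\mathbf M_0$ be the block with indices $(t,x_1,x_2)$ of the
positive semidefinite tensor
\[
\begin{pmatrix}\rho&j^{\top}\\ j&\Sk+\Sp\end{pmatrix}.
\]
Choose $0\le\zeta\in C_c^\infty(\R^2)$ with $\zeta\ge1$ on $[-2,2]^2$, and put
\[
\mathbf M(t,X)=\mathbf 1_{[0,T]}(t)\,\frac1{s^2}\int_{\R^d}
\zeta\Big(\frac{X-x'}s\Big)\,\mathbf M_0(t,dx),\qquad X\in\R^2.
\]
By \eqref{cons}, $\operatorname{Div}\mathbf M$ consists of the smoothed versions of three terms:
the values of $(\rho,j)$ at $t=0,T$, the bounded force from distances above $1$, and
$\frac{\eps^2}4\nabla\Delta\rho$. Its total variation is thus $\lesssim1+\eps^2s^{-3}\lesssim1$.

If $X$ lies in a square of the planar tiling, then
$\mathbf M(t,X)\gtrsim s^{-2}\sum\mathbf M_0(t,Q^*)$, the sum running over the cubes above that
square. By Minkowski's determinant inequality, $\det^{1/3}$, and hence $\det^{1/2}$, is
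superadditive on positive semidefinite $3\times3$ matrices. Therefore
\[
\int_{\R^2}(\det\mathbf M)^{1/2}dX\gtrsim\frac1s\sum_Q\big(\det\mathbf M_0(t,Q^*)\big)^{1/2}.
\]
Finally, $\det\mathbf M_0(t,Q^*)=m_Q\det'(P_Q+\Sp(Q^*))$ by Schur's formula. So \eqref{serre}
gives \eqref{minor}.
\end{proof}

\section{The short-range part of the force}\label{sec:short}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.
Put $\chi_r(z)=\chi(|z|/r)$ and $K^r=\chi_rK$. Fix also an interval $I=[t_1,t_2]\subset[0,T]$ and a
function $\alpha(x)$ with $\|\alpha\|_{C^1_{\rm b}}\le1$. Let
\[
\theta=\frac{3\gamma-1}4\ \text{ in case (II)},\qquad
\theta=\frac\gamma2\ \text{ in cases (I) and (III)}.
\]
With $\cC(x,y):=J(x)\rho(y)-R(x)j(y)$, we define, for a coefficient $\beta(t,x)$ and a
vector-valued kernel $Y$,
\begin{align*}
\cT[\beta,Y]&=\int_I\iint\beta(t,x)\,Y(x-y)\cdot\cC(x,y),\\
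\cQ[\beta,Y]&=i\int_I\iint\beta(t,x)\,\eta\cdot Y(x-y)\,R(x)\rho(y).
\end{align*}
In view of \eqref{Req}, our task is to show that $\cQ[\alpha,K^r_h]$ is small. The functional
$\cT$ appears because, for bounded Lipschitz $H$ and $p=H*\rho$,
\begin{equation}\label{chain}
R\,\partial_tp+J\cdot\nabla p=\int\nabla H(x-y)\cdot\cC(x,y)\,dy.
\end{equation}

Expanding the definitions gives
\begin{equation}\label{CD}
2i\,\cC(x,y)=D(x+h,y)\,\psi(y)\bar\psi(x-h)-\psi(x+h)\bar\psi(y)\,D(y,x-h).
\end{equation}
For $s\ge\ell$ we have $m_s(x\pm h)\le m_{2s}(x)$ and $n_s(x\pm h)\lesssim n_{2s}(x)$. Hence
Lemmas \ref{lem:mor} and \ref{lem:mass} and the Cauchy--Schwarz inequality yield
\begin{gather}
\int_0^T\!\!\int|R|\,m_sn_s\lesssim s^{1-\gamma},\label{B1}\\
\int_0^T\!\!\iint_{|x-y|\le s}n_s(x)|\cC|+\int_0^T\!\!\iint_{s/2\le|x-y|\le s}m_s(x)|\cC|
\lesssim s^{1/2}s^{(1-\gamma)/2}.\label{B2}
\end{gather}

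\subsection{The normal form}
For $\ell\le r\le1$ put $\Gamma(s)=\int_0^s\chi(s'/r)k(s')\,ds'$ and
\[
G^r(z)=\tfrac12\Gamma(|z|)(\eta\cdot\hat z)^2.
\]
This function is chosen so that the vector
\begin{equation}\label{Z}
Z^r(z):=\nabla G^r(z)-\tfrac12(\eta\cdot K^r(z))\,\eta
=\Big(\frac{\Gamma(|z|)}{|z|}-\frac{\Gamma'(|z|)}2\Big)(\eta\cdot\hat z)\,\Pi_z\eta
\end{equation}
is orthogonal to $z$. Let $\omega_r(s)=g(\min(s,r))/s$. Since $\Gamma(s)\lesssim g(\min(s,r))$,
\begin{equation}\label{ker}
|G^r_h(z)|\lesssim g(\min([z],r)),\qquad
|\nabla G^r_h(z)|+|K^r_h(z)|+|Z^r_h(z)|\lesssim\omega_r([z]).
\end{equation}
Indeed, without the average these bounds hold with $|z|$ in place of $[z]$, which settles the case
$|z|\ge2|h|$. For $|z|\le2|h|$, use $\omega_r(s)\le(s/[z])^{\gamma-1}\omega_r([z])$ for $s\le[z]$,
together with $\int_{-1}^1|z+\tau h|^{\gamma-1}d\tau\lesssim|h|^{\gamma-1}$.

\begin{lemma}\label{lem:Z}
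For $\ell\le r\le1$ one has $\int_0^T\!\iint|Z^r_h(x-y)\cdot\cC(x,y)|\lesssim r^\theta$.
\end{lemma}

\begin{proof}
If $d=1$, then $Z^r=0$. In case (II), by \eqref{CD}, \eqref{ker} and Lemmas \ref{lem:mor} and
\ref{lem:mass}, the region $s/2<[x-y]\le s$ contributes
\[
\lesssim\omega_r(s)\,s^{1/2}\Big(\int_0^T\!\!\int\rho\,m_{s}\Big)^{1/2}
\lesssim\omega_r(s)\,s^{1/2}s^{(1-\gamma)/4}=\min(s,r)^\gamma s^{-(1+\gamma)/4}.
\]
As $\gamma>1/3$, the sum over $s$ is $\lesssim r^{(3\gamma-1)/4}$.

Consider case (III) with $d\ge2$, and write $z=x-y$. By \eqref{CD} and a shift of $x$, it suffices
to bound the integral of
\[
|Z^r(z+h'')\cdot D(x\pm2h,y)|\,|\psi(x)||\psi(y)|,
\]
uniformly in $|h''|\le2|h|$. The region $|z|>1$ contributes $\lesssim r^\gamma$. We split the rest
into a ball $|z|\le s$ with $a\le s<2a$, and shells $s/2<|z|\le s$ with $2a\le s\le1$.

If $|z|\ge4|h|$, then $|Z^r(z+h'')|\lesssim\omega_r(|z|)$. Orthogonality to $z+h''$ then gives
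$|Z^r(z+h'')\cdot\hat z|\lesssim|h|\,\omega_r(|z|)/|z|$. If $|z|\le4|h|$, then
$|Z^r(z+h'')|\lesssim|h|a^{\gamma-2}$. Consequently, on the ball or shell of radius $s$,
\[
|Z^r(z+h'')\cdot D|\lesssim
\omega_r(s)\Big(s^{-\gamma/2}g(|z|)^{1/2}|\Pi_zD|+\frac\eps s|D|\Big).
\]
By Lemmas \ref{lem:serre} and \ref{lem:mor}, and since $\eps\le s^{3/2}$, this region contributes
\[
\lesssim\omega_r(s)\big(s^{1-\gamma/2}+\eps s^{-1/2}\big)\lesssim\min(s,r)^\gamma s^{-\gamma/2}.
\]
The sum over $s$ is $\lesssim r^{\gamma/2}$.
\end{proof}

We call a real Lipschitz function $H$ an \emph{$r$-bump} if it is supported in $|z|\le r$ and
\[
|H(z)|+[z]\,|\nabla H(z)|\lesssim g([z])/g(r).
\]
In that case $|H*\rho|\lesssim n_r$. By \eqref{ker}, $\chi_rG^r_h/g(r)$ is an $r$-bump.

\begin{lemma}\label{lem:nf}
Let $\ell\le r\le1$. Then
\begin{equation}\label{nfa}
|\cT[\alpha,\nabla G^r_h]+\cQ[\alpha,K^r_h]|\lesssim r^\theta.
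\end{equation}
If $\beta=\alpha\,(H_1*\rho)\exp(H_2*\rho)$ with $r$-bumps $H_1,H_2$, then
\begin{equation}\label{nfb}
|\cT[\beta,\chi_r\nabla G^r_h]+\cQ[\beta,\chi_rK^r_h]|\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
We treat both expressions at once, taking $\sigma=1$, $\beta=\alpha$ for \eqref{nfa} and
$\sigma=\chi_r$ for \eqref{nfb}. The kernels $Y=\sigma\nabla G^r_h$ and
$\kappa=\sigma\,\eta\cdot K^r_h$ are odd. All kernels are evaluated at $x-y$.

\emph{Step 1.} For $|\tau|\le1$ let $\Phi(\tau)=\Theta_1\Theta_2$, where
\[
\Theta_1=\psi\big(x+\tfrac{1+\tau}2h\big)\bar\psi\big(y-\tfrac{1-\tau}2h\big),\qquad
\Theta_2=\psi\big(y+\tfrac{1-\tau}2h\big)\bar\psi\big(x-\tfrac{1+\tau}2h\big).
\]
Let $D_1,D_2$ be the values of $D$ at the same pairs of points. Exchanging $x$ and $y$ turns
$\Phi(\tau)$ into $\Phi(-\tau)$, and $\Phi(1)=R(x)\rho(y)$. The derivative
$\partial:=\frac h2\cdot(\nabla_x+\nabla_y)$ annihilates functions of $x-y$, and
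\[
\partial_\tau\Theta_1=\partial\Theta_1=\tfrac14\eta\cdot D_1,\qquad
-\partial_\tau\Theta_2=\partial\Theta_2=\tfrac14\eta\cdot D_2.
\]
Hence $\Phi''=\partial^2\Phi-4\,\partial\Theta_1\,\partial\Theta_2$. By \eqref{CD} we also have
$\Phi'(1)=\frac i2\eta\cdot\cC(x,y)$, and so $\Phi'(-1)=-\frac i2\eta\cdot\cC(y,x)$. Integration by
parts in $\tau$ gives
\begin{equation}\label{trap}
\Phi(1)-\Phi(-1)=\frac i2\eta\cdot\big(\cC(x,y)-\cC(y,x)\big)-\int_{-1}^1\tau\,\Phi''\,d\tau.
\end{equation}
Write $\beta(x)=\beta_++\beta_-$ with $\beta_\pm=\frac12(\beta(x)\pm\beta(y))$. In the terms
containing $\beta_+$ we symmetrize in $x,y$, insert \eqref{trap}, and move one derivative
$\partial$ onto $\beta_+$. With \eqref{Z}, the result is
\begin{equation}\label{identity}
\begin{split}
\iint\beta(x)\big(Y\cdot\cC+i\kappa\Phi(1)\big)
={}&\iint\beta_+\sigma\,Z^r_h\cdot\cC+\iint\beta_-\big(Y\cdot\cC+i\kappa\Phi(1)\big)\\
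&+\frac i2\int_{-1}^1\tau\iint\kappa\,\big(\partial\beta_+\,\partial\Phi
+4\beta_+\,\partial\Theta_1\,\partial\Theta_2\big)\,d\tau.
\end{split}
\end{equation}

\emph{Step 2.} After integration over $I$, the first term on the right is $O(r^\theta)$ by Lemma
\ref{lem:Z}. Put $\varrho=[x-y]$ and $\Omega=|\beta_-|+|\partial\beta_+|$, and note that
$|\beta|+\Omega\lesssim1$. By \eqref{CD}, \eqref{ker} and Young's inequality, the remaining terms
are
\begin{equation}\label{rest}
\lesssim\sup_{|\tau|\le1}\sum_{l=1,2}\int_0^T\!\!\iint
\sigma\,\omega_r(\varrho)\big(|D_l|^2+\Omega\,|\Theta_l|^2\big).
\end{equation}
Shifts of $x$ and $y$ by at most $|h|$ change $\varrho$ only by a bounded factor. So Lemma
\ref{lem:mor} bounds the terms with $|D_l|^2$ by
\[
\sum_s\omega_r(s)\min(s,1)\lesssim r^\gamma\log(2/r).
\]
If $\beta=\alpha$, then $\Omega\lesssim\varrho$, and $\varrho\,\omega_r(\varrho)\le r^\gamma$. This
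proves \eqref{nfa}.

\emph{Step 3.} For an $r$-bump $H$ and $|x-y|\le r$ we have
\[
|H(x-z)-H(y-z)|+|h|\big(|\nabla H(x-z)|+|\nabla H(y-z)|\big)
\lesssim\frac{\varrho\,\omega_r(\varrho+|x-z|)}{g(r)},
\]
and the left side vanishes for $|x-z|>2r$. Indeed, if $|x-z|\ge2\varrho$, this follows from the
gradient bound. Otherwise each term is $\lesssim g(\varrho)/g(r)$. Integrating against $\rho(z)$
gives a bound for $\Omega$, up to a term $O(\varrho)$ coming from $\alpha$. After undoing the
shifts, what remains of \eqref{rest} is
\[
\lesssim\frac1{g(r)}\int_0^T\!\!\iiint_{|x-y|,|x-z|\le3r}
g(\varrho)\,\omega_r(\varrho+|x-z|)\,\rho(x)\rho(y)\rho(z).
\]
Split this integral according to $s/2<\varrho+|x-z|\le s$, where $|h|\le s\lesssim r$. By Lemma
\ref{lem:mass} at the scale $s+\ell$, the integral of $g(\varrho)\rho(x)\rho(y)\rho(z)$ over such a
region is $\lesssim s+\ell\lesssim s+a$. The total is
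\[
\lesssim\frac1{g(r)}\sum_{s\lesssim r}s(s+a)^{\gamma-1}\lesssim1,
\]
because $r\ge a$. This proves \eqref{nfb}.
\end{proof}

\subsection{Removing the correction}
It remains to show that $\cT[\alpha,\nabla G^r_h]$ is small. We treat one scale at a time, by a
second use of the normal form.

\begin{lemma}\label{lem:grad}
Let $\ell\le L\le1$, and let $H$ be an $L$-bump with $|\nabla H|\lesssim1/L$. Then
$|\cT[\alpha,\nabla H]|\lesssim\log(2/L)$.
\end{lemma}

\begin{proof}
Put $p=H*\rho$, $q=(\chi_LG^L_h)*\rho$ and $\beta=\alpha pe^q$. Then $|\beta|\lesssim m_L$ and
$|e^q-1|\lesssim L^\gamma n_L$. By \eqref{Req} and \eqref{chain},
\[
\Big[\int\beta R\Big]_{t_1}^{t_2}-\int_I\!\int pe^q\,\nabla\alpha\cdot J
=\cT[\alpha e^q,\nabla H]+\cT[\beta,\nabla(\chi_LG^L_h)]+\cQ[\beta,K_h].
\]
The left side is $O(1)$. Using \eqref{nfb} with $r=L$, we obtain
\[
|\cT[\alpha,\nabla H]|\lesssim1+|\cT[\alpha(e^q-1),\nabla H]|
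+|\cT[\beta,G^L_h\nabla\chi_L]|+|\cQ[\beta,K_h-\chi_LK^L_h]|.
\]
By \eqref{B2}, the two middle terms are $\lesssim L^{\gamma-1}L^{1-\gamma/2}\le1$. The kernel in
the last term vanishes for $|z|\le L/4$, since $|h|\le L/4$, and it is
$\lesssim1+|z|^{\gamma-1}$. By \eqref{B1}, that term is
\[
\lesssim1+\sum_{L\le s\le1}s^{\gamma-1}\int_0^T\!\!\int|R|\,m_sn_s\lesssim\log(2/L).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:short}
In each of the cases {\rm(I)--(III)}, and for $\ell\le r\le1$,
\[
\Big|\int_I\int\alpha\;\eta\cdot(K^r_h*\rho)\,R\,dx\,dt\Big|\lesssim r^\theta.
\]
\end{proposition}

\begin{proof}
Let $L_0$ be the power of $2$ in $[\ell,2\ell)$, and multiply $G^r_h$ by the partition of unity
\[
1=\chi_{L_0}+\sum_{L_0<L\le1}(\chi_L-\chi_{L/2})+(1-\chi_1).
\]
By \eqref{ker}, the piece with index $L\in[L_0,1]$ equals $g(\min(L,r))$ times an $L$-bump whose
gradient is $\lesssim1/L$. For $L=L_0$, the gradient bound holds because $[z]\approx L_0$ on the
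support if $a=0$, while $L_0\approx a$ and $\omega_r([z])\lesssim a^{\gamma-1}$ in case (III). The
last piece has gradient $\lesssim r^\gamma$, and $\iint|\cC|\lesssim1$. So Lemma \ref{lem:grad}
gives
\[
|\cT[\alpha,\nabla G^r_h]|\lesssim r^\gamma+\sum_{L\le1}\min(L,r)^\gamma\log(2/L)
\lesssim r^\gamma\log^2(2/r)\lesssim r^\theta.
\]
The claim now follows from \eqref{nfa}.
\end{proof}

\section{The classical limit}\label{sec:limit}

For a probability measure $\mu$ on phase space, the truncated field
\[
F_r[\mu]:=\big((1-\chi_r)K^0\big)*\rho_\mu
\]
is bounded and continuous. Our test functions are $\varphi=\alpha(x)e^{i\eta\cdot\xi}$ with
$\alpha\in C^1_{\rm b}$, and the functions whose Fourier transform in $\xi$ belongs to
$C_c^\infty(\R^{2d})$. The latter are dense in $\mathcal S$. We can now state the main result.

\begin{theorem}\label{thm:main}
Assume \eqref{hyp} and one of the cases {\rm(I)--(III)}. Let $\psi^\eps$ solve \eqref{hartree},
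with data satisfying \eqref{data} and $w^\eps[\psi^\eps_{\rm in}]\to\mu_{\rm in}$. Then every
sequence $\eps\to0_+$ has a subsequence along which
\[
w^\eps[\psi^\eps(t)]\to\mu(t)\quad\text{in }\mathcal S'(\R^{2d}),\quad\text{for every }t\ge0.
\]
Here $\mu$ is a narrowly continuous curve of probability measures with bounded kinetic energy and
$\mu(0)=\mu_{\rm in}$. It solves \eqref{vlasov} with the unsoftened force, in the sense that
\begin{equation}\label{weak}
\int\varphi\,d\mu(t)-\int\varphi\,d\mu_{\rm in}
=\lim_{r\to0_+}\int_0^t\!\!\int\big(\xi\cdot\nabla_x\varphi
+F_r[\mu(t')]\cdot\nabla_\xi\varphi\big)\,d\mu(t')\,dt'
\end{equation}
for every test function $\varphi$. For $t\le T$ and $0<r\le1$, the integral on the right differs
from its limit by at most $Cr^\theta$, where $C$ depends only on $d,\gamma,W,E,T,\chi$ and
$\varphi$.
\end{theorem}

\begin{proof}
Let $\varphi=\alpha e^{i\eta\cdot\xi}$ and fix $r$. For small $\eps$ we have $\ell\le r$, so
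\eqref{Req} and Proposition \ref{prop:short} give
\begin{equation}\label{approx}
\Big[\int\alpha R\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big(\nabla\alpha\cdot J
+i\alpha\,\eta\cdot\big((K-K^r)_h*\rho\big)R\Big)+O(r^\theta).
\end{equation}
For $\eta=0$ this is just the continuity equation. The right side is
$O(r^{\gamma-1}|t_2-t_1|+r^\theta)$. Since $r$ is arbitrary, the functions $t\mapsto\int\alpha R$
are asymptotically equicontinuous.

Extract a subsequence along which the Wigner transforms converge at all rational times. By
\eqref{RJ} and the equicontinuity, they then converge at all times, and $\int\varphi\,d\mu(t)$ is
continuous in $t$. The measures $\mu(t)$, $t\le T$, are tight, so $\mu$ is narrowly continuous.

The kernels $(K-K^r)_h$ are uniformly bounded and converge locally uniformly to
$(1-\chi_r)K^0$. At each time, the measures $R\otimes\rho$ are bounded, tight and narrowly
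convergent. By \eqref{RJ} and dominated convergence in time, we may pass to the limit in
\eqref{approx}. This gives \eqref{weak} with the stated error. The other test functions are
superpositions of these with $\eta$ in a bounded set.
\end{proof}

\begin{remark}
For $\gamma>1/3$ the principal value is an absolutely convergent symmetrized integral. Indeed, by
lower semicontinuity, Lemmas \ref{lem:mor} and \ref{lem:mass} give
\[
\int_0^T\!\!\iint_{|x-y|<s}|\xi-\xi'|^2\,d\mu\,d\mu\lesssim s,\qquad
\int_0^T\!\!\iint_{s/4<|x-y|<s}d\mu\,d\mu\lesssim s^{(1-\gamma)/2}.
\]
Summing over shells as in Lemma \ref{lem:Z}, we see that the force term in \eqref{weak} equals
\[
\frac12\int_0^t\!\!\iint_{x\ne y}K^0(x-y)\cdot
\big(\nabla_\xi\varphi(x,\xi)-\nabla_\xi\varphi(y,\xi')\big)\,d\mu\,d\mu\,dt',
\]
with an integrable integrand. In this form the equation extends to all $\varphi\in\mathcal S$.
\end{remark}

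The softening disappears in the limit, so case (III) has a purely classical consequence.

\begin{corollary}
Assume \eqref{hyp} with $0<\gamma\le1$, and let $d\ge1$. For every probability measure
$\mu_{\rm in}$ with $\int|\xi|^2d\mu_{\rm in}<\infty$, the Vlasov equation has a global, narrowly
continuous solution in the sense of \eqref{weak}.
\end{corollary}

\begin{proof}
Approximate $\mu_{\rm in}$ narrowly by finite convex combinations of Dirac masses with bounded
kinetic energy. Each of them is the Wigner measure of a finite sum of coherent states. A diagonal
argument produces a sequence satisfying \eqref{data} with Wigner measure $\mu_{\rm in}$. Now apply
Theorem \ref{thm:main} with $a=\eps^{2/3}$.
\end{proof}

\section{The logarithmic case}\label{sec:log}

We finally take $\gamma=0$ in \eqref{hyp}, so that $W(s)\approx\log(1/s)$ for small $s$. Global
well-posedness, propagation of regularity and the conservation laws remain valid \cite{Caz}.

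\begin{theorem}\label{thm:log}
Let $d\ge1$, $\gamma=0$, and either $a=0$ or $a=\eps^{2/3}$. There is a sequence of data which
satisfies \eqref{data}, has bounded total energy and has a Wigner measure $\mu_{\rm in}$, with the
following property. Along no subsequence do the $w^\eps[\psi^\eps(t)]$ converge, for almost all
$t>0$, to a narrowly continuous curve starting from $\mu_{\rm in}$.
\end{theorem}

\begin{proof}
The idea is to store energy in many tiny clusters, which explode at once.

\emph{Step 1.} Let $n=N^d\to\infty$, $s=e^{-n}$ and $\eps=e^{-n^2}$. Let $x_i$ be the points of
$N^{-1}\{1,\dots,N\}^d$. For a real $f\in C_c^\infty$ with $\|f\|_{L^2}=1$, put
\[
\psi(0,x)=n^{-1/2}s^{-d/2}\sum_if\big((x-x_i)/s\big).
\]
The kinetic energy tends to $0$, so every Wigner measure of $\psi(0)$ is carried by $\{\xi=0\}$.
The potential energy is bounded, since each cluster has self-energy $O(n^{-2}\log(1/s))=O(1/n)$
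and the logarithm is locally integrable. As $W\ge0$, the kinetic and the potential energy both
stay bounded for all times.

Let $\chi_i(x)=\chi(4N|x-x_i|)$ and $A(z)=\sqrt{|z|^2+s^2}$. We measure the size of the clusters by
\[
X(t)=\iint B(x,y)\rho(x)\rho(y),\qquad B(x,y)=n\sum_i\chi_i(x)\chi_i(y)A(x-y).
\]
Then $X'=2\int b\cdot j$, where $b(x)=\int\nabla_xB(x,y)\rho(y)\,dy$. Moreover $X(0)\approx s$ and
$X'(0)=0$. We restrict attention to $t\le ne^{-n/2}$. For such times \eqref{cons} gives
$n\int\chi_i\rho=1+o(1)$, so that $|b|\lesssim1$ and $|\nabla b|\lesssim1/s$.

\emph{Step 2.} By \eqref{cons},
\begin{align*}
X''={}&2\iint\Big(\nabla_x^2B:\Sk(x)\rho(y)+\nabla_x\nabla_yB:j(x)\otimes j(y)
-\frac{\eps^2}4\Delta_x^2B\,\rho(x)\rho(y)\Big)\\
&+\iint\big(b(x)-b(z)\big)\cdot K(x-z)\,\rho(x)\rho(z).
\end{align*}
The term with $\eps^2$ tends to $0$. In the first two terms, the part in which both derivatives
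fall on $A$ is nonnegative, because $j\otimes j\le\rho\,\Sk$. All terms involving a derivative or a
difference of a cutoff are $O(n^C)$; here we use $\min(1,|z|)|K(z)|\lesssim1$. The remaining force
term has a nonnegative integrand, so we may insert the factor $\chi_i(z)$. Thus
\[
X''\ge\frac1n\int\big(\nabla A(x-y)-\nabla A(z-y)\big)\cdot K(x-z)\,d\nu-O(n^C),\qquad
\nu=n^2\sum_i(\chi_i\rho)^{\otimes3}.
\]
The measure $\nu$ is symmetric and has mass $1+o(1)$.

Let $\delta$ be the diameter of $\{x,y,z\}$. If $|x-z|=\delta>a$, then $x-y$ and $y-z$ have
nonnegative components along $x-z$, which add up to $\delta$. The integrand is then at least
\[
k(\delta)\,\delta\,(\delta^2+s^2)^{-1/2}\gtrsim(\delta^2+s^2)^{-1/2}.
\]
The set $\{\delta\le a\}$ is $\nu$-null if $a=0$. If $a=\eps^{2/3}$, the energy bound gives
$\nu(\delta\le a)\lesssim n/W(2a)\to0$. Also $\int(\delta^2+s^2)^{1/2}d\nu\lesssim X$. By symmetry
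and the Cauchy--Schwarz inequality, there is therefore $c>0$ such that, for large $n$,
\[
X''\ge\frac c{nX}\qquad\text{as long as }X\le e^{-n/2}.
\]
Hence $X$ reaches $e^{-n/2}$ at a time $t_n\lesssim\sqrt n\,e^{-n/2}$, and
\begin{equation}\label{kick}
X'(t_n)^2\ge\frac{2c}n\log\frac{e^{-n/2}}{X(0)}\gtrsim1.
\end{equation}

\emph{Step 3.} Both $\psi(0)$ and $\psi(t_n)$ satisfy \eqref{data} and have bounded energy. Pass to
a subsequence along which both have Wigner measures. For $\lambda>0$, split the second factor in
$\int b\cdot j=\operatorname{Re}\langle b\psi,-i\eps\nabla\psi\rangle$ at momentum $\lambda$. Since
$\|\eps\diver(b\psi)\|_{L^2}\lesssim1$, we get
\[
|X'(t_n)|\lesssim\lambda+\|\mathbf 1_{|\eps\nabla|>\lambda}\,\psi(t_n)\|_{L^2}.
\]
By \eqref{kick}, the Wigner measure of $\psi(t_n)$ is thus not carried by $\{\xi=0\}$. It differs
from that of $\psi(0)$.

If the data $\psi(0)$ have the property in the theorem, we are done. Otherwise, pass to a
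subsequence along which $w^\eps[\psi(t)]$ converges to a continuous curve starting from the Wigner
measure of $\psi(0)$. As $t_n\to0$, the functions $w^\eps[\psi(t+t_n)]$ converge to the same curve
as distributions in time. That curve does not start from the Wigner measure of $\psi(t_n)$, so the
data $\psi(t_n)$ have the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} T. Alazard and R. Carles, {\it Semi-classical limit of Schr\"odinger--Poisson
equations in space dimension $n\ge3$}, J. Differential Equations {\bf 233} (2007), 241--275.

\bibitem{Caz} T. Cazenave, Semilinear Schr\"odinger equations, Courant Lecture Notes in
Mathematics 10, 2003.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, {\it Global
existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$},
Comm. Pure Appl. Math. {\bf 57} (2004), 987--1014.

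\bibitem{DJ} M. Duerinckx and P.-E. Jabin, {\it A duality method for mean-field limits with
singular interactions: The 2D Vlasov--Poisson equation and fluctuations}, arXiv:2608.04104.

\bibitem{GMMP} P. G\'erard, P. Markowich, N. Mauser, and F. Poupaud, {\it Homogenization limits and
Wigner transforms}, Comm. Pure Appl. Math. {\bf 50} (1997), 323--379.

\bibitem{GV} J. Ginibre and G. Velo, {\it Quadratic Morawetz inequalities and asymptotic
completeness in the energy space for nonlinear Schr\"odinger and Hartree equations}, Quart. Appl.
Math. {\bf 68} (2010), 113--134.

\bibitem{GP} F. Golse and T. Paul, {\it Mean-field and classical limit for the $N$-body quantum
dynamics with Coulomb interaction}, Comm. Pure Appl. Math. {\bf 75} (2022), 1332--1376.

\bibitem{HJ} M. Hauray and P.-E. Jabin, {\it Particle approximation of Vlasov equations with
singular forces: propagation of chaos}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015), 891--940.

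\bibitem{HL} Z. He and Z. Lin, {\it The mean-field limit for the three-dimensional Coulomb system
with independent initial data}, arXiv:2612.42283.

\bibitem{JSZ} S. Jin, C. Sparber, and Z. Zhou, {\it On the classical limit of a time-dependent
self-consistent field system: analysis and computation}, arXiv:1406.3810.

\bibitem{La} L. Lafleche, {\it Propagation of moments and semiclassical limit from Hartree to
Vlasov equation}, J. Stat. Phys. {\bf 177} (2019), 20--60.

\bibitem{LS} L. Lafleche and C. Saffirio, {\it Strong semiclassical limits from Hartree and
Hartree--Fock to Vlasov--Poisson equations}, Anal. PDE {\bf 16} (2023), 891--926.

\bibitem{LiPa} P.-L. Lions and T. Paul, {\it Sur les mesures de Wigner}, Rev. Mat. Iberoamericana
{\bf 9} (1993), 553--618.

\bibitem{MaMa} P. Markowich and N. Mauser, {\it The classical limit of a self-consistent
quantum-Vlasov equation in 3D}, Math. Models Methods Appl. Sci. {\bf 3} (1993), 109--124.

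\bibitem{NN} P. T. Nam and T. T. Nguyen, {\it Propagation of chaos with singular potentials: A
weighted duality approach}, arXiv:2611.25687.

\bibitem{PV} F. Planchon and L. Vega, {\it Bilinear virial identities and applications}, Ann. Sci.
\'Ec. Norm. Sup\'er. {\bf 42} (2009), 261--290.

\bibitem{Sch} S. Schochet, {\it The weak vorticity formulation of the 2-D Euler equations and
concentration-cancellation}, Comm. Partial Differential Equations {\bf 20} (1995), 1077--1104.

\bibitem{Se1} D. Serre, {\it Divergence-free positive symmetric tensors and fluid dynamics}, Ann.
Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 35} (2018), 1209--1234.

\bibitem{Se2} D. Serre, {\it Compensated integrability. Applications to the Vlasov--Poisson
equation and other models of mathematical physics}, J. Math. Pures Appl. {\bf 127} (2019), 67--88.

\bibitem{Se3} D. Serre, {\it Hard spheres dynamics: weak vs strong collisions}, Arch. Ration.
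Mech. Anal. {\bf 240} (2021), 243--264.

\bibitem{Zh} P. Zhang, {\it Wigner measure and the semiclassical limit of Schr\"odinger--Poisson
equations}, SIAM J. Math. Anal. {\bf 34} (2002), 700--718.

\bibitem{ZZM} P. Zhang, Y. Zheng, and N. Mauser, {\it The limit from the Schr\"odinger--Poisson to
the Vlasov--Poisson equations with general data in one dimension}, Comm. Pure Appl. Math. {\bf 55}
(2002), 582--632.

\bibitem{ZM} Y. Zheng and A. Majda, {\it Existence of global weak solutions to one-component
Vlasov--Poisson and Fokker--Planck--Poisson systems in one space dimension with measures as
initial data}, Comm. Pure Appl. Math. {\bf 47} (1994), 1365--1401.

\end{thebibliography}
\end{document}
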